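\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\newcommand{\eps}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\info}[1]{\langle #1 \rangle}

\title{The Furstenberg set estimate for Lipschitz curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} We prove the sharp Furstenberg set estimate for every transversal family of Lipschitz graphs in the plane. It was known for lines, by Ren and Wang, and for $C^2$ transversal families, by Orponen, Py\"or\"al\"a, and Yi. The proof is short and does not use the case of lines. \end{abstract}

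\maketitle

The Furstenberg set problem asks how small a planar set can be if it has an $s$-dimensional intersection with each member of a $t$-dimensional family of lines. Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS1}, proved that its Hausdorff dimension is at least
$$ \gamma(s,t) := \min \Big( s+t, \ \frac{3s+t}{2}, \ s+1 \Big). $$
This is sharp; the middle term comes from a lattice example as in \cite{W}. The estimate has consequences for projections, sum-product problems, and Fourier decay, and the nonlinear versions of these questions call for curves in place of lines. Orponen, Py\"or\"al\"a, and Yi \cite{OPY} extended it to families of $C^2$ graphs in which the difference $h$ of any two members satisfies $|h| + |h'| \gtrsim \|h\|_{C^2}$ at every point. A two-ends inequality for such families was proved in \cite{OWY}.

Transversality is a first order notion, and these results leave open whether the second derivative is needed. In this paper we show that it is not. A $C^2$ bound makes the family look like a family of lines at small scales, and the proof in \cite{OPY} eventually applies the theorem of Ren and Wang. (Shmerkin's nonlinear version \cite{S} of Bourgain's projection theorem \cite{B} also rests on linearization.) A Lipschitz function need not look linear at any scale near the points of a null set, so we will use a different argument.

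For a Lipschitz function $h$ on $[0,1]$, write $\|h\| = \sup |h| + \Lip(h)$. Let $\Lambda \ge 2$. We call a family $\cF$ of Lipschitz functions on $[0,1]$ \emph{$\Lambda$-transversal} if the difference $h$ of any two of its members obeys
\begin{equation} \label{trans} |h(x)| + \frac{|h(x) - h(x')|}{|x - x'|} \ge \frac{\|h\|}{\Lambda} \qquad \textrm{whenever } 0 < |x - x'| \le \frac{1}{\Lambda}. \end{equation}
We give $\cF$ the metric $\|f - g\|$. Throughout, $\dim$ is Hausdorff dimension.

\begin{theorem} \label{main} Let $0 < s \le 1$ and $0 < t \le 2$. Suppose that $\cF$ is $\Lambda$-transversal for some $\Lambda$, and that $\dim \cF \ge t$. If $E \subset \RR^2$ meets the graph of each $f \in \cF$ in a set of dimension at least $s$, then
$$ \dim E \ge \gamma(s,t). $$
\end{theorem}

Suppose that the functions are $C^1$ and that $|h| + |h'| \ge \|h\|/T$ everywhere. Then (\ref{trans}) holds with $\Lambda = 4T$. Indeed, if $|h(x)| < \|h\|/4T$, then $|h| < \|h\|/2T$ between $x$ and $x'$, and so $|h'| > \|h\|/2T$ there. Thus Theorem \ref{main} contains the main theorems of \cite{RW} and \cite{OPY}, and it covers all $C^1$ transversal families, with no modulus of continuity for the derivatives. In Section 2 we deduce the sharp bound for exceptional nonlinear projections in this regularity, and we treat translates of a $C^{1,1}$ convex curve, where \cite{OPY} requires $C^3$. In Section 3 we show that it is not enough to assume that the curves are Lipschitz and overlap in the way that lines do.

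The proof follows the pattern of long multiplication. In the expression $y = mx + c$, the $i^{th}$ digit of $x$ and the $j^{th}$ digit of $m$ combine to affect the $(i+j)^{th}$ digit of $y$. Let $X$ be the set of scales at which the points on a curve branch, and let $M$ be the set of scales at which the curves through a point branch. We show that the heights of the curves are nearly equidistributed at most scales in the sumset $X + M$. The size of this sumset is then bounded below by Mann's theorem on Schnirelmann density \cite{M}.

Several ingredients have precedents. The principle that a measure which is almost invariant under a convolution is uniform at the corresponding scales is due to Hochman \cite{H}. For lines, branching at many scales is known to force large projections; see Orponen \cite{O}, Orponen and Shmerkin \cite{OS2}, and Cohen, Shmerkin, Wang, and Zakharov \cite{CSWZ}. Restarting an argument at a well-chosen minimum of a branching function is a device from \cite{KS} and \cite{OS1}. We take the ratio between consecutive scales to be large, so that a bounded loss per scale is negligible, as in Guth's multilinear Kakeya estimate for Lipschitz curves \cite{Gu}. Besides Mann's theorem, we quote only Green's arithmetic removal lemma \cite{Gr}, Frostman's lemma, and basic facts about entropy and dimension.

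\section{The proof of the Furstenberg estimate}

Unless we say otherwise, the constants in $\lesssim$ and $O(\cdot)$ depend only on $\Lambda$. By (\ref{trans}), the map
\begin{equation} \label{embed} f \mapsto \big( f(0), f(1/\Lambda) \big) \end{equation}
is a bi-Lipschitz embedding of $\cF$ into $\RR^2$.

\subsection{Reduction to a random incidence} \label{subsecreduc}

We will prove the following discretized estimate.

\begin{theorem} \label{discrete} For $0 < s \le 1$, $0 < t \le 2$ and $\eps > 0$, there is an $\eta = \eta(s,t,\eps) > 0$ so that the following holds for every $\Lambda$ and all $\delta < \delta_0(s,t,\eps,\Lambda)$.

Let $\cF$ be $\Lambda$-transversal, with $\|f\| \le \Lambda$ for all $f \in \cF$. Let $(x,f)$ be a random element of $[0,1] \times \cF$ taking finitely many values. Suppose that for $\delta \le r \le 1$, for all balls $B \subset \cF$ and all intervals $I$ of radius $r$,
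\begin{equation} \label{frost} \PP( f \in B ) \le \delta^{-\eta} r^t, \qquad \PP( x \in I \mid f ) \le \delta^{-\eta} r^s. \end{equation}
Then it takes at least $\delta^{\eps - \gamma(s,t)}$ squares of side $\delta$ to cover the values of $(x, f(x))$.
\end{theorem}

Theorem \ref{main} follows in a standard way. We use the discrete Frostman lemma \cite[Lemma 3.13]{FO}: a subset of a fixed ball in $\RR$ or $\RR^2$ with Hausdorff content $\cH^s_\infty \ge m$ contains a $\delta$-separated set $P$ with $|P| \gtrsim m \delta^{-s}$, which has $\lesssim (r/\delta)^s$ points in each ball of radius $r \ge \delta$. By (\ref{embed}), it also applies to bounded subsets of $\cF$.

Decrease $s$ and $t$ slightly, pass to a subfamily, and enlarge $\Lambda$. In this way we can assume that $\|f\| \le \Lambda$ on $\cF$, that $\cH^t_\infty(\cF) \ge c$, and that $\cH^s_\infty \{ x : (x,f(x)) \in E \} \ge c$ for all $f \in \cF$, for some $c > 0$. Suppose that $\dim E < \gamma - 2\eps$. For any $n_0$, we can cover $E$ by sets $E_n$, $n \ge n_0$, where $E_n$ is a union of at most $2^{n(\gamma - 2\eps)}$ squares of side $2^{-n}$. Pigeonholing twice, we find an $n \ge n_0$ and a subfamily of content $\gtrsim c n^{-2}$, on which $\cH^s_\infty \{ x : (x,f(x)) \in E_n \} \gtrsim c n^{-2}$. Apply the discrete Frostman lemma with $\delta = 2^{-n}$ to the subfamily and to each of these sets. Then choose $f$, and afterwards $x$, uniformly from the resulting finite sets. For large $n_0$, this pair contradicts Theorem \ref{discrete}.

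\subsection{Information and active scales}

Let $K$ be a large integer, to be fixed later. For finitely valued random variables $A$ and $A'$, we write $\info{A \mid A'}$ for minus the logarithm, in base $K$, of the conditional probability of the observed value of $A$ given the observed value of $A'$. We define $\info{A}$ similarly. These are non-negative random variables, and they obey the chain rule $\info{A, A'} = \info{A'} + \info{A \mid A'}$.

For real random variables, we write $U \preceq_n V$ if $\EE (U - V)_+ \lesssim n / \log K$, and we omit the subscript when $n = 1$. Such inequalities can be added or chained, and the subscripts then add. We need two facts.

\begin{itemize}
\item[(I1)] $\info{A \mid A', A''} \preceq \info{A \mid A'}$.
\item[(I2)] If each value of $A'$ is compatible with $O(K^a)$ values of $A$, then $\info{A \mid A'} \preceq a$. In particular, if $a = 0$, then $\info{A} \preceq \info{A'}$.
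\end{itemize}

In both cases, the difference $Z$ of the two sides satisfies $\EE K^Z \lesssim 1$. Since $K^{Z_+} \le 1 + K^Z$, Jensen's inequality gives $\EE Z_+ \lesssim 1/\log K$.

Now let $(x,f)$ be as in Theorem \ref{discrete}, and choose $N$ with $K^{-N} \le \delta < K^{-N+1}$. Moving $x$ by at most $\delta$, we can assume that $x \in K^{-N} \ZZ \cap [0,1)$. This changes (\ref{frost}) and the conclusion by constant factors. We round $x$, $f$, and the heights as follows.

Let $x_i$ be $x$ rounded down to $K^{-i} \ZZ$. So $x_0 = 0$ and $x_N = x$.

The preimages under (\ref{embed}) of the $K$-adic squares of side $K^{-j}$ are called cells of level $j$. Each has diameter $O(K^{-j})$, and a set of diameter $O(K^{-j})$ meets $O(1)$ of them. We pick a function in each non-empty cell, and we let $f_j$ be the one picked in the level $j$ cell containing $f$. Then $f_{j+1}$ determines $f_j$, and $\|f - f_j\| \lesssim K^{-j}$. By (\ref{frost}), for $N$ large,
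\begin{equation} \label{frostinfo} \info{x_b \mid f} \ge sb - 2\eta N, \qquad \info{f_b} \ge tb - 2\eta N \qquad (0 \le b \le N). \end{equation}

For heights we use a shifted grid. Given $\omega \in [0,1)$, let $q^{(k)}$ denote the real number $q$ rounded down to $\omega + K^{-k} \ZZ$. The half-open intervals of this grid are the intervals of level $k$. For $i + j \ge 8$, let $D_{ij}$ be the event that one of the numbers $f(x_i)$ and $f(x_i) - f_j(x_i)$ lies within $C_1 K^{-i-j}$ of $\omega + K^{8-i-j} \ZZ$. Here $C_1$ is a large constant depending on $\Lambda$. Averaging over $\omega$, we can fix it so that
\begin{equation} \label{shift} \sum_{i,j < N} \PP(D_{ij}) \lesssim K^{-8} N^2. \end{equation}
Finally, put $y = f(x)^{(N)}$ and $z = (x,y)$. Our goal is to show that $z$ takes many values.

The sets of \emph{active scales} are the random sets
$$ X := \{ 0 \le i < N : \info{x_{i+1} \mid x_i, f} \ge \eta \}, \qquad M := \{ 0 \le j < N : \info{f_{j+1} \mid f_j, z} \ge \eta \}. $$
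Given $x_i$, there are $K$ choices for $x_{i+1}$. Given $f_j$ and $z$, with $j < N$, there are $O(K)$ choices for $f_{j+1}$. To see this, take $x' = x \pm 1/\Lambda$ in $[0,1]$. The number $f(x')$ lies in a known interval of length $O(K^{-j})$. By (\ref{trans}), knowing it to accuracy $K^{-j-1}$ locates $f$ to within $O(K^{-j-1})$. Also, there are $O(1)$ choices for $f_0$. By the chain rule and (I2), there is therefore a random variable $R \ge 0$ with $\EE R \lesssim N / \log K$ so that, for all $0 \le b \le N$,
\begin{equation} \label{count} \info{x_b \mid f} \le |X \cap [0,b)| + \eta N + R, \qquad \info{f_b \mid z} \le |M \cap [0,b)| + \eta N + R. \end{equation}

\subsection{Mixed differences and translation invariance}

The next lemma describes what happens in a single window of scales. Think of $\xi$ as a horizontal position, $\mu$ as a slope, $c$ as an intercept, and $v$ as the resulting height. The function $G$ replaces the product of $\xi$ and $\mu$, and it is arbitrary.

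Fix a length $\lambda > 0$. For probability measures on $\RR$, let
$$ W(\nu, \nu') := \sup \Big\{ \int \phi \, d\nu - \int \phi \, d\nu' \ : \ |\phi| \le 1, \ \Lip(\phi) \le 1/\lambda \Big\}. $$
This metric is invariant under the translations $T_q$, $q \in \RR$.

\begin{lemma} \label{rigid} Let $\xi, \mu, c, v$ be finitely valued random variables, with $c$ and $v$ real and
$$ |v - c - G(\xi, \mu)| \le \beta \lambda. $$
Suppose that the joint law of $\xi$ and $(\mu, c)$ is within $\theta$, in total variation, of the product of the two marginals. Suppose the same for $\mu$ and $(\xi, v)$.

Let $\Omega$ be a set of quadruples $(\xi, \xi', \mu, \mu')$ that has probability at least $p$ when the four entries are drawn independently from the laws of $\xi$ and $\mu$. Then there is a quadruple in $\Omega$ for which the law $\nu$ of $c$ satisfies
$$ W(\nu, T_\Delta \nu) \lesssim \frac{\theta + \beta}{p}, \qquad \Delta := G(\xi,\mu) - G(\xi',\mu) + G(\xi',\mu') - G(\xi,\mu'). $$
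\end{lemma}

\begin{proof} Let $\nu_\mu$ be the law of $c$ given $\mu$, and let $\sigma_\xi$ be the law of $v$ given $\xi$. Put $d(\xi,\mu) = W(T_{G(\xi,\mu)} \nu_\mu, \sigma_\xi)$, and let $\phi_{\xi,\mu}$ attain the supremum in this distance. By the two hypotheses on total variation, the average of $d$ over independent $\xi$ and $\mu$ is within $O(\theta)$ of
$$ \EE \big[ \phi_{\xi,\mu}(c + G(\xi,\mu)) - \phi_{\xi,\mu}(v) \big] \le \beta. $$
Let $\bar d(\xi)$ be the average of $d(\xi, \cdot)$. We can find a quadruple in $\Omega$ with
$$ d(\xi,\mu) + d(\xi',\mu) + d(\xi',\mu') + d(\xi,\mu') + \bar d(\xi) \lesssim (\theta + \beta)/p. $$
Comparing $\sigma_\xi, \nu_\mu, \sigma_{\xi'}, \nu_{\mu'}, \sigma_\xi$ in turn, we see that the first four terms bound $W(\sigma_\xi, T_\Delta \sigma_\xi)$. The measure $\nu$ is the average of the $\nu_\mu$, so it is within $\bar d(\xi)$ of an average of translates of $\sigma_\xi$. Hence $W(\nu, T_\Delta \nu) \le W(\sigma_\xi, T_\Delta \sigma_\xi) + 2 \bar d(\xi)$.
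\end{proof}

\subsection{Equidistribution at sums of active scales}

Fix an integer $0 \le J \le N$. For $0 \le i, k \le N$, define
$$ j(i,k) := \max(k + 1 - i, J), \qquad \cB(i,k) := \big( x_i, \ f_{j(i,k)}, \ f(x_i)^{(k)} \big), $$
$$ \tau_J(i,k) := \info{ f(x_i)^{(k+1)} \mid \cB(i,k) }. $$
The data $\cB(i,k)$ confine the graph of $f$, over an interval of length $K^{-i}$, to a curved tube of height $O(K^{-k})$. The quantity $\tau_J(i,k)$ is close to $1$ when the curves are evenly distributed across this tube.

A triple $(i,j,k)$ is \emph{active} if $i \in X$, $j \in M$, $0 \le k < N$, and $i + j - k \in \{1,2,3\}$. It \emph{fails} if it is active, $j \ge J$, and $\tau_J(i,k) < 1 - \eta$. Here is the main lemma.

\begin{lemma} \label{saturate} If $K$ is large in terms of $\Lambda$, and $0 < \eta \le 1$, then the expected number of failing triples is
$$ \lesssim \Big( K^{-\eta} + K^7 \sqrt{\frac{\log K}{N}} \Big) N^2. $$
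\end{lemma}

\begin{proof} We can discard the $O(N)$ triples with $i < 16$ or $i + j > N - 8$. Fix one of the remaining pairs $(i,j)$, with $j \ge J$. Write $\ell = i + j$ and $\lambda = K^{-\ell}$, and put
$$ \xi = x_{i+8}, \qquad \mu = f_{j+8}, \qquad c = f(x_i), \qquad a = f_j(x_i), \qquad w = y - f_j(x), $$
$$ \hat c = c^{(\ell+8)}, \qquad v = w^{(\ell+8)} + a, \qquad G(\xi,\mu) = (\mu - f_j)(\xi) - (\mu - f_j)(x_i). $$
We have $|G| \lesssim \lambda$ and
$$ w + a - c - G(\xi,\mu) = \big[ y - f(x) \big] + \big[ (f - \mu)(x) - (f - \mu)(x_i) \big] + \big[ (\mu - f_j)(x) - (\mu - f_j)(\xi) \big]. $$
Since $\Lip(f - \mu) \lesssim K^{-j-8}$ and $\Lip(\mu - f_j) \lesssim K^{-j}$, each bracket is $O(K^{-8} \lambda)$. Therefore
\begin{equation} \label{approx} |v - \hat c - G(\xi,\mu)| \lesssim K^{-8} \lambda. \end{equation}

\emph{Step 1: approximate independence.} Define
$$ \cP_{ij} = \big( x_i, f_j, c^{(i+j-8)} \big), \qquad \cQ_{ij} = \big( x_i, f_j, w^{(i+j-8)} \big). $$
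For fixed $i$, the variables $\xi$ and $c$ do not depend on $j$, and the $\cP_{ij}$ become finer as $j$ increases. For fixed $j$, the variables $\mu$ and $w$ do not depend on $i$, and the $\cQ_{ij}$ become finer as $i$ increases. Using Shannon entropy with natural logarithms, consider the sum of conditional mutual informations
$$ I_{ij} := \big[ H(\xi \mid \cP_{ij}) - H(\xi \mid \cP_{i,j+16}) \big] + \big[ H(\mu \mid \cQ_{ij}) - H(\mu \mid \cQ_{i+16,j}) \big]. $$
The first bracket telescopes in $j$ and the second in $i$. Since $H(\xi \mid x_i)$ and $H(\mu \mid f_j)$ are $O(\log K)$, we get $\sum I_{ij} \lesssim N \log K$, and so
\begin{equation} \label{telescope} \sum_{i,j} \sqrt{I_{ij}} \lesssim N^2 \sqrt{(\log K)/N}. \end{equation}

To apply Lemma \ref{rigid}, we need to condition on the same data in both brackets. Let
$$ \cC = \big( x_i, f_j, c^{(\ell-8)}, (\hat c - a)^{(\ell-8)} \big), \qquad \cC^* = \big( x_i, f_j, v^{(\ell-8)}, w^{(\ell-8)} \big). $$
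The number $v$ is within $O(\lambda)$ of $c$, and the numbers $\hat c - a$ and $w$ are within $O(\lambda)$ of $c - a$. If $C_1$ is large enough, it follows that $\cC = \cC^*$ outside $D_{ij}$.

Now $\cC$ determines $\cP_{ij}$, while $\cP_{i,j+16}$ determines $(\cC, \mu, \hat c)$. So the mutual information of $\xi$ and $(\mu, \hat c)$ given $\cC$ is at most $I_{ij}$. In the same way, $\cC^*$ determines $\cQ_{ij}$, while $\cQ_{i+16,j}$ determines $(\cC^*, \xi, v)$. So the mutual information of $\mu$ and $(\xi, v)$ given $\cC^*$ is at most $I_{ij}$. By Pinsker's inequality, each of these two joint laws is within $O(\sqrt{I_{ij}})$, in total variation, of its conditionally independent version.

Replacing $\cC^*$ by $\cC$ changes the second joint law by at most $\PP(D_{ij})$. It changes the conditionally independent version by at most three times as much, by the triangle inequality. We conclude that, conditionally on $\cC$, the variables $\xi, \mu, \hat c, v$ satisfy the two total variation hypotheses of Lemma \ref{rigid} with some $\theta = \theta(\cC)$, where
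\begin{equation} \label{theta} \EE \theta \lesssim \sqrt{I_{ij}} + \PP(D_{ij}). \end{equation}

\emph{Step 2: activity survives the conditioning.} Let $C_2 \lesssim 1$ bound the number of cells of level $j+1$ that meet a ball of radius $K^{-j-1}$. Call a value of $\cC$ \emph{spread} if, conditionally on it, no set of $3$ values of $x_{i+1}$ and no set of $C_2$ values of $f_{j+1}$ has probability at least $1 - 1/K$. We claim that
\begin{equation} \label{spread} \PP( i \in X, \ j \in M, \ \cC \textrm{ is not spread} ) \lesssim K^{-\eta} + \PP(D_{ij}). \end{equation}
For each value of $\cC$ that violates the condition on $f_{j+1}$, let $\Sigma(\cC)$ be a set witnessing this. For all other values, let $\Sigma$ be empty. The probability that $\Sigma(\cC)$ is non-empty and $f_{j+1} \notin \Sigma(\cC)$ is at most $1/K$. On the other hand, $\cC^*$ is a function of $(f_j, z)$. When $j \in M$, the observed value of $f_{j+1}$ has probability at most $K^{-\eta}$ given $(f_j, z)$. Hence
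$$ \PP( j \in M, \ f_{j+1} \in \Sigma(\cC) ) \le \PP(D_{ij}) + \PP( j \in M, \ f_{j+1} \in \Sigma(\cC^*) ) \le \PP(D_{ij}) + C_2 K^{-\eta}. $$
The condition on $x_{i+1}$ is handled in the same way, because $\cC$ is a function of $(x_i, f)$. This proves (\ref{spread}).

\emph{Step 3: a translation of size roughly $\lambda$.} Condition on a spread value of $\cC$. Let $\Omega$ consist of the quadruples of possible values with
$$ |\xi - \xi'| \ge K^{-i-1}, \qquad \|\mu - \mu'\| \ge K^{-j-1}. $$
Since $\cC$ is spread, $\Omega$ has probability at least $K^{-2}$. For a quadruple in $\Omega$, let $h = \mu - \mu'$. The mixed difference in Lemma \ref{rigid} is $\Delta = h(\xi) - h(\xi')$, and so $|\Delta| \lesssim \lambda$.

For a lower bound, note that $\mu$ and $\mu'$ are within $O(K^{-j-8})$ of two functions whose values at $x_i$ lie in one interval of level $\ell - 8$. Since $i \ge 16$, this gives $|h(x_i)| \lesssim K^{-j-8}$. Since $\Lip(h) \lesssim K^{-j}$, we also have $|h(\xi)| \lesssim K^{-j-8}$. For large $K$, this is less than $\|h\|/2\Lambda$, and $|\xi - \xi'| \le 1/\Lambda$. So (\ref{trans}) gives $|\Delta| \ge \|h\| |\xi - \xi'| / 2\Lambda$.

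Let $\nu$ be the conditional law of $c$. It is within $K^{-8}$ of the conditional law of $\hat c$ in the metric $W$. By (\ref{approx}) and Lemma \ref{rigid}, there is a number $\Delta$ with
\begin{equation} \label{invariant} K^{-2} \lambda \lesssim |\Delta| \lesssim \lambda, \qquad W(\nu, T_\Delta \nu) \lesssim K^2 (\theta + K^{-8}). \end{equation}

\emph{Step 4: equidistribution.} We keep conditioning on the same value of $\cC$. Let $\ell - k \in \{1,2,3\}$. Then $j(i,k) \le j$, so $x_i$ and $f_{j(i,k)}$ are fixed. By the definition of $\tau_J$, the event $\tau_J(i,k) < 1 - \eta$ has the form $c \in Z$. Here $Z$ is a union of intervals of level $k+1$, with fewer than $K^{1-\eta}$ of them in each interval of level $k$.

Choose $\phi$ with $0 \le \phi \le 1$ and $\Lip(\phi) \le 1/\lambda$, equal to $1$ on $Z$ and supported in the $\lambda$-neighborhood of $Z$. Let $n = \lceil K^{-k}/|\Delta| \rceil$, so that $n \lesssim K^5$. Recall that $|\Delta| \lesssim \lambda \le K^{-k-1}$. A progression of $n$ terms with step $\Delta$ comes within $\lambda$ of $O(K^{1-\eta})$ of the intervals that make up $Z$, and it has $O(K^{-k-1}/|\Delta|)$ terms near each of them. So the average of $\phi$ over any such progression is $O(K^{-\eta})$. By (\ref{invariant}),
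$$ \nu(Z) \le \int \phi \, d\nu \le \frac{1}{n} \sum_{m=0}^{n-1} \int \phi \, d T_{m\Delta} \nu + n W(\nu, T_\Delta \nu) \lesssim K^{-\eta} + K^7 \theta + K^{-1}. $$

Combining this with (\ref{theta}) and (\ref{spread}), we find that $(i,j,k)$ fails with probability
$$ \lesssim K^{-\eta} + K^7 \big( \sqrt{I_{ij}} + \PP(D_{ij}) \big). $$
The lemma follows by summing and using (\ref{shift}) and (\ref{telescope}).
\end{proof}

\subsection{Adding up the scales}

Different levels $k$ will be equidistributed in tubes of different lengths $K^{-i}$. The next lemma shows that they all contribute to the information in $z$, provided that we use only a bounded number of lengths.

\begin{lemma} \label{account} If $S \subset \{0, \dots, N-1\}$ is non-empty and has at most $L$ elements, then
$$ \sum_{k=0}^{N-1} \max_{i \in S} \tau_J(i,k) \ \preceq_{LN} \ \info{z \mid f_J} - \info{x \mid f}. $$
\end{lemma}

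\begin{proof} Let $i < i'$ be consecutive elements of $S \cup \{0, N\}$, and let $0 \le k < N$. By the chain rule,
$$ \tau_J(i,k) = \info{ f(x_i)^{(k+1)} \mid \cB(i,k), x_{i'} } + m_k, $$
$$ \textrm{where} \quad m_k := \info{ x_{i'} \mid \cB(i,k) } - \info{ x_{i'} \mid \cB(i,k), f(x_i)^{(k+1)} }. $$
The pair $(x_{i'}, f_{j(i,k)})$ determines $f(x_{i'}) - f(x_i)$ up to an error $O(K^{-i-j(i,k)}) = O(K^{-k-1})$. So by (I2) we may replace $f(x_i)$ by $f(x_{i'})$, at both levels $k$ and $k+1$. Using (I1) and $j(i',k) \le j(i,k)$, we get
$$ \info{ f(x_i)^{(k+1)} \mid \cB(i,k), x_{i'} } \preceq \info{ f(x_{i'})^{(k+1)} \mid x_{i'}, f_{j(i,k)}, f(x_{i'})^{(k)} } \preceq \tau_J(i',k). $$
Also, (I1) shows that $0 \preceq m_k$ and that $m_k \preceq \info{x_{i'} \mid \cB(i,k)} - \info{x_{i'} \mid \cB(i,k+1)}$. Therefore
$$ \sum_{k=0}^{N-1} \big( \tau_J(i,k) - \tau_J(i',k) \big)_+ \preceq_N \info{x_{i'} \mid \cB(i,0)} - \info{x_{i'} \mid \cB(i,N)} \preceq \info{x_{i'} \mid x_i, f_J} - \info{x_{i'} \mid x_i, f}. $$
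When we sum over the consecutive pairs $i < i'$, the right-hand sides add up to $\info{x \mid f_J} - \info{x \mid f}$. Next, $j(N,k) = J$ for $k < N$, and so
$$ \sum_{k=0}^{N-1} \tau_J(N,k) = \info{ y \mid x, f_J, f(x)^{(0)} } \preceq \info{y \mid x, f_J}. $$
Finally, $\max_{i \in S} \tau_J(i,k)$ is at most $\tau_J(N,k)$ plus the sum of $(\tau_J(i,k) - \tau_J(i',k))_+$ over the consecutive pairs. Adding the two estimates proves the lemma.
\end{proof}

\subsection{Popular sums}

We recall two theorems of additive combinatorics.

Mann's theorem \cite{M} concerns sets $A, A'$ of non-negative integers that both contain $0$. If $|A \cap [1,m]| \ge \alpha m$ and $|A' \cap [1,m]| \ge \alpha' m$ for all $m \ge 1$, then $|(A + A') \cap [1,m]| \ge \min(1, \alpha + \alpha') m$ for all $m \ge 1$. If the hypotheses hold only for $m \le n$, then so does the conclusion, as we see by adding all integers larger than $n$ to both sets.

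Green's removal lemma \cite{Gr} says that for each $\eta_0 > 0$ there is a $\rho > 0$ with the following property. If $A_1, A_2, A_3$ are sets of integers in $[-2N, 2N]$, and $a_1 + a_2 = a_3$ has at most $\rho N^2$ solutions with $a_r \in A_r$, then all the solutions can be destroyed by deleting at most $\eta_0 N$ elements from each set. (It is stated for finite abelian groups; we apply it in $\ZZ / 10N \ZZ$.)

\begin{lemma} \label{popular} For $s, \kappa \in (0,1]$ and $\eps > 0$, there are $\eta_0, \rho > 0$ so that the following holds for large $N$ and all $0 \le n \le N$. Suppose that $A, A'$ are sets of integers in $[0,N)$, and that
$$ |A \cap [0,b)| \ge sb - \eta_0 N, \qquad |A' \cap [0,b)| \ge \kappa b - \eta_0 N \qquad (b = 0, \dots, n). $$
Then at least $\min(1, s + \kappa) n - \eps N$ integers $m \in [0,n)$ have $\rho N$ or more representations $m = a + a' + e$ with $a \in A$, $a' \in A'$, and $e \in \{0,1,2\}$.
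\end{lemma}

\begin{proof} Let $\eps' = \min(s, \kappa, \eps)/10$ and $\eta_0 = (\eps')^2$, and take $\rho$ from the removal lemma. Let $V$ be the set of $m \in [0,n)$ with fewer than $\rho N$ representations. There are at most $\rho N^2$ pairs in $A \times A'$ whose sum lies in $V - \{0,1,2\}$. So we can delete at most $\eta_0 N$ elements from each of $A$ and $A'$ to obtain sets $A_*$ and $A'_*$ for which $A_* + A'_* + \{0,1,2\}$ contains at most $3 \eta_0 N$ elements of $V$.

Let $b_0 \in \{0, \dots, n\}$ minimize $|A_* \cap [0,b)| - (s - \eps') b$. This function vanishes at $0$ and is at least $\eps' b - 2 \eta_0 N$, so $b_0 \le 2 \eps' N$. By minimality,
$$ |A_* \cap [b_0, b_0 + m)| \ge (s - \eps') m \qquad (0 \le m \le n - b_0). $$
Define $b_0'$ in the same way from $A_*'$ and $\kappa$, and put $n' = n - b_0 - b_0' - 1$. If $n' < 1$ there is nothing to prove. Otherwise, the case $m = 1$ shows that $b_0 \in A_*$. So the set $((A_* - b_0) \cap [0,\infty)) + \{0,1\}$ contains $0$, and it has at least $(s - \eps') m$ elements in $[1,m]$ for each $m \le n'$. The same holds for $A_*'$, with $\kappa$ in place of $s$.

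By Mann's theorem, $A_* + A'_* + \{0,1,2\}$ has at least $\min(1, s + \kappa - 2\eps') n'$ elements in $[0,n)$. After removing those in $V$, at least $\min(1, s + \kappa) n - 9 \eps' N - 1$ are left.
\end{proof}

\subsection{The multiscale argument}

We now prove Theorem \ref{discrete}. In this subsection, the constants in $O(\eps)$ are absolute. We can assume that $\eps < s$. Put
$$ u = \gamma(s,t) - s = \min \Big( t, \frac{s+t}{2}, 1 \Big), \qquad \kappa = (u - s)_+ + \eps. $$
Then $0 < \kappa \le 1$, and
\begin{equation} \label{kappa} t - \kappa \ge u - \eps, \qquad \min(1, s + \kappa) \ge u. \end{equation}
Take $\eta_0$ and $\rho$ from Lemma \ref{popular}, with $\rho \le 1$, and let $\eta = \min(\eta_0/4, \eps)$. Choose an integer $L$ with $(1 - \rho/3)^L \le \eps/10$. Let $S$ be the set formed by $L$ independent uniform samples from $\{0, \dots, N-1\}$, independent of $(x,f)$.

Let $j_*$ be the least minimizer of $|M \cap [0,j)| - \kappa j$ over $0 \le j \le N$. Then
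\begin{equation} \label{jstar} |M \cap [0,j_*)| \le \kappa j_*, \qquad |M \cap [j_*, j_* + b)| \ge \kappa b \quad (0 \le b \le N - j_*). \end{equation}
Call a level $k$ \emph{rich} if, for at least $\rho N / 3$ values of $i$, there is an active triple $(i,j,k)$ with $j \ge j_*$. A rich level is \emph{missed} if none of these values of $i$ lies in $S$. The expected number of missed levels is at most $\eps N / 10$.

We apply Lemmas \ref{saturate} and \ref{account} to each $J \in [0,N]$ that is a multiple of $\lceil \eps N \rceil$. There are at most $1 + 1/\eps$ such $J$. Any given $i$ lies in $S$ with probability at most $L/N$. Choose $K$ large in terms of $\eps, \eta, L, \Lambda$, and then take $N$ large. By Markov's inequality, the following statements hold simultaneously with probability at least $1/2$.

\begin{itemize}
\item We have $R \le \eta N$, and at most $\eps N$ levels are missed.
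\item For each of these $J$, at most $\eps N$ triples with $i \in S$ fail.
\item For each of these $J$, the left side in Lemma \ref{account} exceeds the right side by at most $\eps N$.
\end{itemize}

Consider an outcome for which they hold. By (\ref{frostinfo}) and (\ref{count}), we have $|X \cap [0,b)| \ge sb - \eta_0 N$ for all $b \le N$. In view of (\ref{jstar}), we can apply Lemma \ref{popular} to $X$ and $(M - j_*) \cap [0,\infty)$, with $n = N - j_*$. If $m$ is one of the integers that it provides, then $k = m + j_* - 3$ is a rich level, unless $k < 0$. So by (\ref{kappa}) there are at least $u(N - j_*) - \eps N - 3$ rich levels.

Let $J$ be the largest multiple of $\lceil \eps N \rceil$ with $J \le j_*$. All but $2 \eps N$ of the rich levels satisfy $\max_{i \in S} \tau_J(i,k) \ge 1 - \eta$. Therefore
$$ \info{z \mid f_J} - \info{x \mid f} \ge u (N - j_*) - O(\eps) N. $$
For the levels before $J$, we use (\ref{frostinfo}), (\ref{count}), (\ref{jstar}) and (\ref{kappa}) to get
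$$ \info{f_J} - \info{f_J \mid z} \ge t J - \kappa j_* - 4 \eta N \ge u j_* - O(\eps) N. $$
Finally, $\info{x \mid f} \ge (s - 2\eta) N$ by (\ref{frostinfo}). Adding these three inequalities and using the chain rule, we obtain
$$ \info{z} = \info{z \mid f_J} + \info{f_J} - \info{f_J \mid z} \ge (s + u - O(\eps)) N. $$

So values of $z$ with probability at most $K^{-(\gamma - O(\eps))N}$ carry at least half of the total mass. Hence $z$ takes at least $\frac12 K^{(\gamma - O(\eps))N}$ values. A square of side $\delta$ accounts for $O(K^2)$ of them, and $K$ does not depend on $\delta$. After renaming $\eps$, this proves Theorem \ref{discrete}, and Theorem \ref{main} with it.

\section{Two applications}

A transversal family can be viewed as a set equipped with nonlinear projections $\pi_x(f) = f(x)$, as in the work of Peres and Schlag \cite{PS}. For orthogonal projections in the plane, the following bound is due to Ren and Wang \cite{RW}, and it is sharp.

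\begin{cor} \label{proj} Let $\cF$ be a compact $\Lambda$-transversal family of dimension $t$. For $0 < u \le \min(t,1)$,
$$ \dim \{ x \in [0,1] : \dim \pi_x(\cF) < u \} \le \max(2u - t, 0). $$
\end{cor}

\begin{proof} By countable stability, we can assume that $u < \min(t,1)$. Suppose that the set in question has dimension greater than some $s > \max(2u - t, 0)$. Choose $t' < t$ with $s + u < \gamma(s,t')$, and choose a probability measure $\nu$ on $\cF$ giving mass $\lesssim r^{t'}$ to balls of radius $r$. In this proof the constants may depend on all these data.

For each exceptional $x$, cover $\pi_x(\cF)$ by intervals of lengths $2^{-n}$, $n \ge n_0$, using at most $2^{nu}$ of length $2^{-n}$. For some $n$, the intervals of length $2^{-n}$ cover the image of a set $\cF_x$ with $\nu(\cF_x) \gtrsim n^{-2}$. We pigeonhole $n$ and apply the discrete Frostman lemma with $\delta = 2^{-n}$. This gives a set $P$ of such points $x$, with $n^{-2} \delta^{-s} \lesssim |P| \lesssim \delta^{-s}$, which has $\lesssim (r/\delta)^s$ points in each interval of length $r \ge \delta$.

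Choose $x$ uniformly from $P$ and, independently, choose $f$ according to $\nu$. Condition on the event that $f \in \cF_x$ and that $f \in \cF_{x'}$ for at least $c n^{-2} |P|$ points $x' \in P$. For a small constant $c$, this event has probability $\gtrsim n^{-2}$. Then round $f$ to a $\delta$-net of $\cF$. The resulting pair satisfies (\ref{frost}), with $t'$ in place of $t$ and $O(n^4)$ in place of $\delta^{-\eta}$. But the points $(x,f(x))$ lie in $O(\delta^{-s-u})$ squares of side $\delta$. For large $n_0$, this contradicts Theorem \ref{discrete}.
\end{proof}

Here is a natural source of rough transversal families. Let $G$ be a Lipschitz function on $[0,1]^2$, and suppose that
$$ |G(x,m) - G(x',m) - G(x,m') + G(x',m')| \sim |x - x'| \, |m - m'|. $$
For example, this holds if $\partial_x \partial_m G$ is a measurable function lying between two positive constants. Let $h$ be the difference of the functions $c + G(\cdot, m)$ and $c' + G(\cdot, m')$. All the difference quotients of $h$ have size $\sim |m - m'|$, and $h = c - c' + O(|m - m'|)$. So these functions form a transversal family, whose metric is comparable to the Euclidean metric on the pairs $(m,c)$. By rescaling, any bounded rectangle may replace $[0,1]^2$.

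In particular, we can take $G(x,m) = \varphi(x - m)$, where $\varphi'$ is bi-Lipschitz. Thus Theorems \ref{main} and \ref{discrete} hold for the translates of any $C^{1,1}$ convex curve with curvature bounded below. The argument of Elekes, Nathanson, and Ruzsa \cite{ENR} then gives a fractal form of their convex sum-product theorem.

\begin{cor} Suppose that $\varphi : \RR \to \RR$ is $C^1$ and that $\varphi'$ is bi-Lipschitz. If $A \subset \RR$ is a compact set of dimension $s > 0$, then
$$ \dim \big[ (A + A) \times (\varphi(A) + \varphi(A)) \big] \ge \min \Big( \frac{5s}{2}, \ 1 + s \Big). $$
\end{cor}

\begin{proof} Since $\varphi'$ has only one zero, $\dim \varphi(A) = s$. So the curves $y = \varphi(x - m) + c$, with $m \in A$ and $c \in \varphi(A)$, form a family of dimension at least $2s$. Each of them contains the points $(m + a, c + \varphi(a))$ with $a \in A$, and these form an $s$-dimensional subset of the product. Now apply Theorem \ref{main} with $t = 2s$.
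\end{proof}

\section{On weaker notions of transversality}

The elementary bounds for Furstenberg sets, such as those in \cite{W}, use only the way in which two tubes overlap. One may ask whether this property, together with a uniform Lipschitz bound on the curves themselves, could replace (\ref{trans}). It cannot.

\begin{prop} Let $b \ge 3$ be an integer, and let $s = \log 2 / \log b$. There are a compact set $A \subset [0,1]$ of dimension $s$ and uniformly Lipschitz functions $f_p$ on $[0,1]$, indexed by $p \in A \times A$, so that
$$ \sup |f_p - f_q| \sim |p - q|, \qquad \diam \{ x \in A : |f_p(x) - f_q(x)| \le r \} \lesssim \frac{r}{|p - q|} \quad (p \ne q, \ r > 0), $$
while the graph of every $f_p$ over $A$ lies in $A \times A$. This set has dimension $2s < \gamma(s, 2s)$.
\end{prop}

\begin{proof} Give the ring $\mathbb{F}_2[[T]]$ the absolute value with $|T| = 1/b$. Define $\psi( \sum a_n T^n ) = \sum a_n b^{-n-1}$, where $a_n \in \{0,1\}$, and let $A$ be the image of $\psi$. Then $\psi$ is bi-Lipschitz, and $A$ and $A \times A$ are self-similar sets of dimensions $s$ and $2s$. For $p = (\psi(m), \psi(c))$, define $f_p(\psi(u)) = \psi(mu + c)$. Extend $f_p$ linearly across the gaps of $A$, and by a constant to the right of $A$. These functions are uniformly Lipschitz, and they map $A$ into $A$.

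If $q = (\psi(m'), \psi(c'))$, then $|f_p - f_q|(\psi(u)) \sim |(m - m') u + (c - c')|$. Taking $u = 0$ and $u = 1$, we see that the supremum is $\sim |p - q|$. If $|c - c'| > |m - m'|$, this expression is $\sim |p - q|$ for every $u$, and the diameter bound is trivial. Otherwise $|m - m'| \sim |p - q|$, and any two points $u, u'$ at which the expression is $\lesssim r$ satisfy $|m - m'| \, |u - u'| \lesssim r$.
\end{proof}

In this example, nearby curves are not close in the Lipschitz norm. That closeness is what we used in (\ref{approx}) to convert a change of slope into a translation of the heights.

\end{document}
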